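\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,enumerate,fullpage}

\def\reals{\mathbb{R}}
\def\FF{\mathbb{F}}
\let\eps\varepsilon
\def\Hh{\widehat{H}}
\def\xx{\mathbf{x}}
\def\MM{\mathcal{M}}
\def\UU{\mathcal{U}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\par\noindent\textbf{Proof.}}{\hfill$\Box$\par\medskip}

\begin{document}

\title{Superlinear Lower Bounds for Collinearity Testing and Segment
Concurrency in the Algebraic Decision Tree Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of deciding whether $n$ points in the plane contain
a collinear triple. We show that a decision tree for this problem, each of
whose tests is the sign of a polynomial in the coordinates of a constant
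number of points, has depth $\Omega\bigl(n\,2^{(\log n)^{\delta}}\bigr)$, for
any $\delta<1/3$. The degrees and the coefficients of the polynomials are
unrestricted. The same bound holds for deciding whether three of $n$ segments
are concurrent, in algebraic decision trees of any constant degree, whose
tests may involve the entire input. Previously, only $\Omega(n\log n)$ was
known in such generality. Thus the decision trees of depth $O(n\log^2 n)$ that
Kane, Lovett, and Moran (2019) found for \textsc{3Sum} have no counterpart for
these two \textsc{3Sum}-hard problems.

A central ingredient is a way of gluing quasi-polynomially many copies of a
graph so that the edges are heavily shared, while any few copies fit together
like a tree.
\end{abstract}

%-------------------------------------------------------------------------
\section{Introduction}
%-------------------------------------------------------------------------

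Let $P$ be a set of $n$ points in the plane. The problem of
\emph{collinearity testing}, also known as general position testing, asks
whether some line contains three points of $P$. It can be solved in $O(n^2)$
time~\cite{EOS}, and it is one of the original \textsc{3Sum}-hard problems of
Gajentaan and Overmars~\cite{GO}. We also consider the following close relatives.
\begin{enumerate}[(i)]
\item \emph{Segment concurrency.} Given the endpoints of $n$ arbitrary
segments in the plane, decide whether three of the segments have a common point.
\item \emph{Linear dependence.} Given $n$ vectors in $\reals^3$, decide whether
three of them are linearly dependent.
\end{enumerate}

We study these problems in the decision-tree model, where an algorithm pays
only for the signs of the polynomials that it evaluates on the input. The
polynomials have to be restricted in some way, for otherwise $O(n\log n)$ tests
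suffice~\cite{Gr}. Two restrictions are customary. A tree is
\emph{$s$-local} if each test involves at most $s$ input objects, and it has
\emph{degree $d$} if each test has degree at most $d$. Work on upper bounds
often imposes both restrictions, with $s$ and $d$ constant; see, e.g.,~\cite{AES}.

Erickson and Seidel~\cite{ES} proved that collinearity testing needs
$\Omega(n^2)$ tests if only orientation tests, and certain other special
tests, are allowed. The history of \textsc{3Sum} shows that such a bound may
say little about more general tests. That problem needs $\Omega(n^2)$ linear
tests on three numbers each~\cite{Er}. Yet Gr{\o}nlund and Pettie~\cite{GP}
solved it with roughly $n^{3/2}$ tests on four numbers each, and Kane, Lovett,
and Moran~\cite{KLM} with $O(n\log^2n)$ tests on six numbers each.

It has remained open whether collinearity testing behaves in the same way.
Subquadratic trees are known when all the points lie on a few algebraic
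curves~\cite{BCILOS}, and when two of three color classes do~\cite{AES}. In the
uniform setting, the truly subquadratic \textsc{3Sum} algorithm of Alman and
Vassilevska Williams~\cite{AV} has been extended to collinearity testing with
small integer coordinates~\cite{DPS}. In the other direction, as far as we
know, the best lower bound that holds for all constant values of $s$ and $d$ is
the $\Omega(n\log n)$ bound obtained by counting connected
components~\cite{BenOr,SY}. That method cannot give more, because there are
only $2^{O(n\log n)}$ components to count~\cite{Wa}.

We show that collinearity testing has no local decision trees of depth
$n\log^{O(1)}n$. Specifically, for any constant $s$ and any $\delta<1/3$, every
$s$-local tree, of whatever degree, has depth
\[
\Omega\left(n\,2^{(\log n)^{\delta}}\right).
\]
The depth remains $n\log^{\omega(1)}n$ even when a test may involve
$(\log n)^{1/40}$ points. For problems (i) and (ii) we obtain the displayed
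bound for trees of any constant degree, with no locality assumption.

Like Erickson and Seidel, we construct an input in general position, in which
each of many triples can be made collinear without affecting most tests, and,
as in~\cite{Er}, we use quantities of widely different orders of magnitude.
The difference is that we collapse a triple by moving a large part of the
input. The motion has three components. None of them can be seen by looking at
few points, and their \emph{product} is concentrated on one triple.

\paragraph{Gluing without short cycles.}
One of the three components deforms a single copy of a plane drawing of a
graph, among many copies that share edge directions. To conceal it, the copies
have to be glued together in a locally tree-like manner. This calls for a
finite group without short cycles of cosets, in the spirit of the acyclic
groups of Otto~\cite{Otto}. Size is critical here. To beat $n\log n$, the
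number of copies that share an edge must be much larger than the logarithm of
the order of the group. We achieve this for graphs that have a succinct
description by quadratic equations.

The gluing is presented in Section~\ref{sec:glue}, and the lower bound for
collinearity testing in Section~\ref{sec:main}. Section~\ref{sec:ext} treats
problems (i) and (ii), as well as randomized trees. Logarithms are to base $2$.

%-------------------------------------------------------------------------
\section{Gluing copies of a graph without short cycles} \label{sec:glue}
%-------------------------------------------------------------------------

\paragraph{Tags.}
Fix integers $s\ge3$ and $F\ge2$, and put $L:=4s^2+1$. Let $\Hh$ be a bipartite
graph with nonempty vertex classes $J$ and $K$, put $V:=J\cup K$, and let $p$
be a prime with
\begin{equation}\label{eq:p}
p>2s\,(2F|V|^2)^s .
\end{equation}
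In particular, $p>(4L)^2$. We assume that each vertex $v$ has a \emph{tag}
$b(v)\in\{0,1\}^N\subseteq\FF_p^N$, whose initial coordinate $b_0(v)$ is $1$, that
the tags within a class are distinct, and that the following holds.
\begin{enumerate}[(T1)]
\item For each class there is a system of quadratic forms over $\FF_p$,
including all the forms $x_i^2-x_0x_i$, whose common zeros with $x_0=1$ are
exactly the tags of that class.
\item If $u$ and $v$ are in different classes, and $b(u)$ is in the linear span
of the tags of the neighbors of $v$, then $u$ is a neighbor of $v$.
\end{enumerate}
Call a set $S\subseteq V$ a \emph{closed forest} if $|S|\le4s$, the subgraph
induced by $S$ is a forest, and no vertex outside $S$ has two neighbors in $S$.

\subsection{Products of tag matrices}

Fix one class, and let $\MM$ be the span of the matrices $bb^T$, over the tags
$b$ of that class. Each quadratic form in (T1) gives a linear equation that holds
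on $\MM$. Hence every $M\in\MM$ satisfies $M_{ii}=M_{0i}$. Moreover, if
$uu^T\in\MM$ and $u\ne0$, then $u$ is a zero of all the forms, so $u_0\ne0$ and
$u$ is a multiple of a tag.

A sequence $M_1,\ldots,M_q$ of nonzero matrices of $\MM$ is \emph{blocked} if
$M_1\Omega_1M_2\cdots\Omega_{q-1}M_q=0$ for all skew-symmetric matrices
$\Omega_1,\ldots,\Omega_{q-1}$.

\begin{lemma}\label{lem:blocked}
If $M_1,\ldots,M_q$ is blocked, then there are indices $a<c$ and tags
$b^{(a)},\ldots,b^{(c-1)}$ such that $M_a$ is a multiple of $b^{(a)}b^{(a)T}$,
$M_c$ is a multiple of $b^{(c-1)}b^{(c-1)T}$, and, for $a<r<c$, $M_r$ has rank
two and is a linear combination of $b^{(r-1)}b^{(r-1)T}$ and $b^{(r)}b^{(r)T}$.
\end{lemma}

\begin{proof}
Let $W_r$ be the sum of the column spaces of $M_r\Omega_{r-1}\cdots\Omega_1M_1$,
over all choices of the $\Omega$'s. For $w\ne0$, the vectors $\Omega w$ fill the
hyperplane $w^\perp$. Hence $W_r=M_r(w^\perp)$ if $W_{r-1}$ is the line
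$\langle w\rangle$, and $W_r$ is the column space of $M_r$ if $r=1$ or
$\dim W_{r-1}\ge2$. Let $c$ be the first index with $W_c=0$. Then $W_{c-1}$ is a
line $\langle w\rangle$, and $M_c$ vanishes on $w^\perp$. So $M_c$ is a multiple
of $ww^T$, and we may take $w$ to be a tag $b^{(c-1)}$.

We now go backwards. Suppose that $W_r$ is spanned by a tag $b=b^{(r)}$. If $M_r$
has rank one, we stop with $a:=r$. Otherwise $r>1$, $W_{r-1}$ is a line
$\langle w\rangle$, and $M_r(w^\perp)=\langle b\rangle$. Thus $M_r$ has rank two
and its kernel lies in $w^\perp$, so its column space contains both $w$ and $b$.
Complete $b$ to a basis $b,u$ of this space, and write
\[
M_r=\alpha\,bb^T+\beta\,(bu^T+ub^T)+\gamma\,uu^T .
\]
If $w$ were parallel to $b$, then $M_r(b^\perp)=\langle b\rangle$ would give
$\gamma=0$, so $M_r=bz^T+zb^T$ for some $z$. The equations $M_{ii}=M_{0i}$ then
read $2b_iz_i=z_i+z_0b_i$. As $b_i\in\{0,1\}$, they give $z=z_0b$, contradicting
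that the rank is two. So we can take $u=w$. Now
$M_r(w^\perp)=\langle b\rangle$ gives $\beta=0$, and $\gamma\neq0$. Hence
$ww^T\in\MM$, and $W_{r-1}$ is spanned by a tag $b^{(r-1)}$, with which we continue.
\end{proof}

\subsection{The group}

For an edge $e=jk$, with $j\in J$ and $k\in K$, put
$x_e:=b(j)b(j)^T\otimes b(k)b(k)^T$. Let $G_e$ be the additive group
$\FF_px_e$, and let $G_v$ be the span of the $x_e$ over the edges $e$ at $v$. Each
nonzero element of $G_v$ has the form $M\otimes M'$, where the factor that
belongs to the class of $v$ is $b(v)b(v)^T$. A \emph{word} is a sequence of
nonzero elements $g_r=M_r\otimes M'_r\in G_{v_r}$, for $r=1,\ldots,q$, with
$1\le q\le L$. It is \emph{alive} if neither $(M_r)$ nor $(M'_r)$ is blocked.

\begin{lemma}\label{lem:group}
There is a group $G$, with $\log|G|=O(s^6N^2\log p)$, and there are
homomorphisms $G_v\to G$, which agree on the edge groups $G_e$, such that the
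product in $G$ of every word that is alive is different from $1$.
\end{lemma}

\begin{proof}
Put $\omega:=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and
choose random $2\times N$ matrices $T_0,\ldots,T_L,T'_0,\ldots,T'_L$ over
$\FF_p$. Let $\Xi$ be the linear map that sends $M\otimes M'$ to the matrix with
$(L+1)\times(L+1)$ blocks, of size $4\times4$, whose block $(r-1,r)$ is
\[
(T_{r-1}MT_r^T\omega)\otimes(T'_{r-1}M'T_r'^T\omega),\qquad r=1,\ldots,L,
\]
and whose other blocks vanish. Since $b^TT^T\omega Tb=0$ for all $b$ and $T$, we
have $\Xi(g)\Xi(g')=0$ for $g,g'\in G_v$. So $g\mapsto I+\Xi(g)$ is a
homomorphism on each $G_v$. For a word of length $q$, block $(0,q)$ of the
product of the images is the tensor product of
\[
T_0M_1(T_1^T\omega T_1)M_2\cdots(T_{q-1}^T\omega T_{q-1})M_qT_q^T\omega
\]
and of its primed analog. The matrices $T^T\omega T$ span the skew-symmetric
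matrices. Hence, if the word is alive, some entry of this block is a nonzero
polynomial, of degree at most $4L$, in the random entries. By the
Schwartz--Zippel lemma, it vanishes with probability at most $4L/p<p^{-1/2}$.

The number of words is at most $L(|V|p^{N^2})^L<p^{L(N^2+2)}$. Therefore some
$2L(N^2+2)$ of these representations detect all the words that are alive. We let
$G$ be the product of that many copies of $\mathrm{GL}_{4L+4}(\FF_p)$.
\end{proof}

Words of length one are alive, so we regard the groups $G_v$ and $G_e$ as
subgroups of $G$. We also have
\begin{equation}\label{eq:edges}
G_e\cap G_{e'}=\{1\}\qquad\text{for } e\ne e' .
\end{equation}
Indeed, distinct tags of one class are linearly independent. If $e$ and $e'$
share a vertex $v$, then $x_e$ and $x_{e'}$ are independent in $G_v$. If they do
not, then every word $(\alpha x_e,\alpha'x_{e'})$ is alive.

For $g\in G$, we write $[g,v]$ for the pair $(v,gG_v)$, and $[g,e]$ for the pair
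$(e,gG_e)$. We think of $g$ as a \emph{copy} of $\Hh$, with vertices $[g,v]$ and
edges $[g,e]$. For $e=jk$, the edge $[g,e]$ determines its endpoints $[g,j]$ and $[g,k]$.

\paragraph{Excluding short cycles.}
Let $S$ be a closed forest. We turn it into a tree $S^+$, with $|S|$ edges, by
joining a new vertex $*$ to one \emph{root} in each component. The new vertex
and the new edges get trivial groups. Let $X_S$ be the graph with the vertices
$[g,v]$ and the edges $[g,e]$, for $g\in G$ and for $v$ and $e$ in $S^+$.

\begin{lemma}\label{lem:girth}
The graph $X_S$ has no cycle of length less than $L$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the free product of the groups $G_v$, for $v\in S^+$,
amalgamated along the edge groups of $S^+$. We use the basic fact of Bass--Serre
theory that the groups $G_v$ embed in $\Gamma$, and that the graph defined like
$X_S$, with $\Gamma$ in place of $G$, is a tree~\cite[Section~I.4.4]{Serre}. The
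natural map from this tree to $X_S$ is a bijection on the edges at each vertex.
A cycle of length less than $L$, translated so as to pass through some $[1,v]$,
thus lifts to a path that ends at $(v,\gamma G_v)$, where $\gamma\notin G_v$,
although the image of $\gamma$ in $G$ lies in $G_v$. Consequently, the kernel of
$\Gamma\to G$ contains a nontrivial element $g_1\cdots g_q$, with
$g_r\in G_{v_r}$, $v_r\in S$, and $q\le L$.

Write this element with $q$ as small as possible. Then no $g_r$ is trivial, and
$v_r\ne v_{r+1}$. By Lemma~\ref{lem:group}, the sequence of matrices of one of
the two classes is blocked. Let $u_a,\ldots,u_{c-1}$ be the vertices of that class
whose tags are given by Lemma~\ref{lem:blocked}, and let $a\le r\le c$. If $v_r$
is in that class, its matrix has rank one, so either $r=a$ and $v_r=u_a$, or
$r=c$ and $v_r=u_{c-1}$. If $v_r$ is in the other class, the one or two tags
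$b(u)$ that make up its matrix lie in the column space of that matrix. By (T2),
these vertices $u$ are neighbors of $v_r$, and $g_r$ is a combination of the
corresponding elements $x_{uv_r}$.

It follows that $u_r$ is equal or adjacent to each of $v_r$ and $v_{r+1}$. Since
$S$ is closed, $u_r\in S$. Hence, in $\Gamma$, we have $g_a\in G_{u_a}$,
$g_c\in G_{u_{c-1}}$, and $g_r\in G_{u_{r-1}}G_{u_r}$ for $a<r<c$. So
$g_a\cdots g_c\in G_{u_a}\cdots G_{u_{c-1}}$, which is a shorter expression, a contradiction.
\end{proof}

\subsection{Selecting the copies}

\begin{lemma}\label{lem:copies}
There is a set $I\subseteq G$, with $|I|\ge F|G|/p$, such that the incidence graph
between the copies $g\in I$ and their edges $[g,e]$ has no cycle that contains at most $s$ copies.
\end{lemma}

\begin{proof}
Select each copy independently with probability $2F/p$. A cycle through a given
copy, with $q\ge2$ copies, is specified by edges $e_1,\ldots,e_q$ of $\Hh$, with
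$e_1\ne e_2$, and by elements $h_r\in G_{e_r}$ with $h_1\cdots h_q=1$.
By~\eqref{eq:edges}, $h_3,\ldots,h_q$ determine $h_1$ and $h_2$. So a selected copy
lies on a short selected cycle with probability at most
\[
\sum_{q=2}^s|V|^{2q}\,p^{q-2}\,(2F/p)^{q-1}\le\frac12 ,
\]
by~\eqref{eq:p}. We discard all the copies that do.
\end{proof}

Given points $p_v\in\reals^2$, a \emph{redrawing} of a graph is a family of
vectors $w_v\in\reals^2$ such that, for each edge $e=jk$, we have
$w_j-w_k=\lambda_e(p_j-p_k)$ for some real $\lambda_e$. (These are the parallel
redrawings of rigidity theory~\cite{Wh}.) The next proposition is all that we
need from this section. It says that, as far as a few copies and edges can tell,
redrawing one copy is the same as moving the shared vertices and applying a
homothety to each copy.

\begin{proposition}\label{prop:absorb}
Let $S$ be a closed forest, with points $p_v$ and a redrawing $w$. Let
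$i\in I_0\subseteq I$, and let $E_0$ be a set of edges $[g,e]$, with $e$ in $S$,
such that $|I_0|+|E_0|\le s$. Then there are vectors $d[g,v]$, vectors $d_g$, and
reals $\lambda_g$, such that
\[
d[g,v]+\lambda_gp_v+d_g=
\begin{cases} w_v& \text{if } g=i,\\ 0&\text{if } g\in I_0\setminus\{i\},\end{cases}
\qquad\text{for all } v\in S,
\]
and $d[g,j]-d[g,k]$ is a multiple of $p_j-p_k$ for each $[g,jk]\in E_0$. These
quantities are bounded in terms of $s$ and of the magnitudes of the $p_v$, $w_v$, and $\lambda_e$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:copies}, the incidence graph between the copies of $I_0$ and
their edges over $S$ is a forest. Delete $i$ from it. Each remaining component
contains at most one edge of the form $[i,e]$. Give all the members of this
component the value $\lambda(\cdot):=\lambda_e$. Give the value $0$ to the members
of components without such an edge, and to the remaining edges of $E_0$.

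The edges $[g,e]$, for $g\in I_0$ and $e$ in $S^+$, together with $E_0$, are at most
$4s^2$ edges of $X_S$. By Lemma~\ref{lem:girth} they form a forest, so we can
prescribe the difference of $d$ along each of them. For an edge $e=jk$ of $S$ we
prescribe $d[g,j]-d[g,k]=\lambda([g,e])(p_j-p_k)$. For a root $v$ we let
$d[g,v]-d[g,*]$ be $w_v$ if $g=i$, and $\lambda(g)p_v$ otherwise. Summing along
paths of $S$, we see that the last prescription then holds for every $v\in S$. It
remains to put $d_g:=-d[g,*]$, $\lambda_i:=0$, and $\lambda_g:=-\lambda(g)$ for $g\ne i$.
\end{proof}

%-------------------------------------------------------------------------
\section{The lower bound for collinearity testing} \label{sec:main}
%-------------------------------------------------------------------------

We keep the parameters $s\ge3$ and $F\ge2$. The notation $\tilde O(\cdot)$ hides
a fixed power of $\log(s\log F)$ and an absolute constant.

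\paragraph{An overview of the construction.}
Draw a bipartite graph, of average degree about $F$, with its classes on two
vertical lines, at the points $p_j=(1,\sigma_j)$ and $p_k=(0,\sigma_k)$. The two
endpoints of an edge are collinear with the point at infinity of slope
$\sigma_j-\sigma_k$. We take many slightly perturbed copies of the drawing, glued
as in Section~\ref{sec:glue}, so that each point at infinity serves about $F$
copies. This gives $\Omega(F)$ collinear triples per point. A little noise then
puts the points in general position.

Suppose that the heights are numbers $y_j$ and $z_k$ that satisfy
$y_jz_k=c_k-a_j$ on all the edges, for some $a_j$ and $c_k$. Then the drawing has
an unexpected redrawing. When the heights are changed to $\sigma'_j$ and
$\sigma'_k$, this redrawing persists, except for an error of
$(\sigma'_j-y_j)(\sigma'_k-z_k)$ on the edge $jk$. By changing the height of one
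vertex $k$, and of only one of its neighbors, and by redrawing only one copy, we
can thus cancel the noise on a single triple.

The redrawing is concealed by Proposition~\ref{prop:absorb}. To conceal the
changes of height, we need a large family of solutions of $y_jz_k=c_k-a_j$. In
the family that we construct, any $s$ of the numbers $z_k$ vary independently. We
ask less of the $y_j$. The vertices $j$ have $F$ different labels, and the heights
of any $s$ label classes vary independently, and only approximately so. Noise
covers up the difference.

\subsection{The graph}

Put $R:=4s+1$, $m:=R^2s+1$, and $\Lambda:=(sF^s)^m$, and let $B$ be the smallest
power of two with
\begin{equation}\label{eq:B}
B\ge2R^2\left(mRs\,2^{m+2}F\Lambda\right)^R .
\end{equation}
Thus $\log B=O(s^5\log F)$. Let $\UU$ be the set of the $m\times s$ matrices with
entries in $\{0,\ldots,B-1\}$. For each \emph{label} $\ell\in\{1,\ldots,F\}$, put
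$\gamma_\ell:=(1,\ell,\ldots,\ell^{s-1})^T$. We denote by $e_1,\dots,e_s$ the
standard basis of $\reals^s$.

The class $K$ of our graph $\Hh$ is a subset of $\UU$, chosen below. The class $J$
consists of all the pairs $j=(\ell,A)$, where $\ell=\ell(j)$ is a label and $A$ is an
integer $m\times s$ matrix with entries of absolute value at most $BF^s$. We join
$C\in K$ to $(\ell,A)$ if
\begin{equation}\label{eq:adj}
C-(Ce_1)\gamma_\ell^T=A .
\end{equation}
Each $C$ has exactly one neighbor with each label. Two matrices share their
neighbor with label $\ell$ if and only if their difference has the form $u\gamma_\ell^T$.

\paragraph{Choosing the matrices.}
The \emph{rank} of a set $X\subseteq\UU$ is the dimension of the span of all the
columns of the differences $C-C'$, for $C,C'\in X$. Call $X$ \emph{deficient} if its
rank is at most $|X|-2$. Call $C\in K$ \emph{good} if it lies in no deficient subset
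of $K$ of size at most $R$. Let $H$ be the subgraph of $\Hh$ induced by the good
matrices and their neighbors.

\begin{lemma}\label{lem:sample}
We can choose $K$ so that $H$ is nonempty, $|V(H)|\le 2|E(H)|/F$, and membership in
$K$ is decided by a Boolean circuit of size $\tilde O(s^{10}\log F)$.
\end{lemma}

\begin{proof}
Let $\rho$ be the power of two in $[2F\Lambda/B^m,\,4F\Lambda/B^m)$. Identify $\UU$
with the field of order $2^t$, where $t=ms\log B=O(s^9\log F)$. Take a random
polynomial of degree less than $R$ over this field, and put $C$ in $K$ if the first
$\log(1/\rho)$ bits of its value at $C$ vanish. These events have probability $\rho$
and are $R$-wise independent. With fast multiplication~\cite{GG}, the circuit has size $\tilde O(Rt)$.

A deficient set of size $q\le R$ that contains a given $C$ is described by an
$m\times(q-1)s$ matrix of differences, of some rank $r\le q-2$. Such a matrix is
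determined by $r$ of its rows and $r$ of its columns. So there are at most
\[
R(mRs)^R(2B)^{(q-2)m+R^2s}=R(mRs)^R(2B)^{(q-1)m-1}
\]
such sets. Multiplying by $\rho^{q-1}$, summing over $q$, and using~\eqref{eq:B}, we
see that a matrix of $K$ is good with probability at least $1/2$. Fix a polynomial
for which there are at least $\rho|\UU|/2\ge F\Lambda|\UU|/B^m$ good matrices.

Each class of $\{0,\ldots,B-1\}^s$ modulo $\mathbb{Z}\gamma_\ell$ contains a vector
that leaves this box when $\gamma_\ell$ is added to it. Hence there are at most
$sF^sB^{s-1}$ classes. Applying this to each row and to each label, we find that at
most $F\Lambda|\UU|/B^m$ vertices of $J$ have a neighbor. So at least half of the
vertices of $H$ are good matrices, and each of these has degree $F$.
\end{proof}

\begin{lemma}\label{lem:closed}
Any set of at most $2s$ vertices of $H$ is contained in a closed forest of $\Hh$.
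\end{lemma}

\begin{proof}
We first claim that a connected subgraph of $\Hh$ with at most $4s$ vertices, one of
them in $H$, has no cycle. After adding one vertex, if needed, we may assume that it
contains a good matrix. Consider a cycle with $q$ matrices. The differences
$u_r\gamma_{\ell_r}^T$ of consecutive matrices sum to zero, and the labels $\ell_r$
are not all equal. The first two columns give the independent relations
$\sum u_r=\sum\ell_ru_r=0$, so these $q$ matrices form a deficient set. The other
matrices of the subgraph can be added one at a time, each sharing a neighbor with an
earlier one, and each raises the rank by at most one. We get a deficient set of at
most $R$ matrices, one of them good, which is impossible.

Now start with the given set and, as long as some outside vertex has two neighbors
in it, add that vertex. By the claim, the set induces a forest as long as it has at
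most $4s$ vertices. So each step reduces the number of components, and there are
fewer than $2s$ steps.
\end{proof}

\paragraph{Supplying the tags.}
Encode a vertex of $K$ by the bits of its entries, and a vertex $(\ell,A)$ of $J$ by
the bits of the entries of $\gamma_\ell$ and of $A$, the latter shifted by $BF^s$. In
both classes, the valid encodings are recognized by a circuit of
$\tilde O(s^{10}\log F)$ \textsc{nand} gates. The tag of a vertex consists of a $1$,
its encoding, and the values of all the gates, padded with zeros to a common length
$N=\tilde O(s^{10}\log F)$. Let $p$ be the smallest prime that satisfies~\eqref{eq:p},
so that $\log p=O(s^{10}\log F)$.

The gate relations are quadratic, and so, after homogenization, are the conditions
that the output is $1$ and that the padding is $0$. This gives (T1). When one vertex
is fixed, \eqref{eq:adj} is a system of linear equations in the tag of the other one.
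Since $p>4BF^s$, a tag satisfies it modulo $p$ only if it does so over the integers.
This gives (T2). Section~\ref{sec:glue} thus applies to $\Hh$, and yields a group $G$
and a set $I\subseteq G$, with
\begin{equation}\label{eq:size}
\log|G|=\tilde O\left(s^{36}\log^3F\right).
\end{equation}

\paragraph{The heights.}
Equation~\eqref{eq:adj} already has the form that we want, with $\gamma_\ell$ in the
role of $y_j$ and $Ce_1$ in the role of $z_k$. However, many matrices have the same
first column. A small fractional-linear transformation separates them.

\begin{lemma}\label{lem:chart}
There are vectors $Y_j\in\reals(\eps)^s$ and $Z_k\in\reals(\eps)^{m+1}$, and matrices
$A_j$ and $C_k$, for $j\in J$ and $k\in K$, whose entries are rational functions of
$\eps$ that are bounded as $\eps\to0$, with the following properties.
\begin{enumerate}[(a)]
\item $Z_kY_j^T=C_k-A_j$ for each edge $jk$ of $\Hh$.
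\item $Y_j=\gamma_{\ell(j)}+O(\eps)$.
\item The vectors $Z_k$ of any at most $s$ good matrices are linearly independent over $\reals(\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an $s\times m$ matrix $\Phi$, put $\bar C:=C(I+\Phi C)^{-1}=(I+C\Phi)^{-1}C$. Then
\[
\bar C-\bar A=(I+C\Phi)^{-1}(C-A)(I+\Phi A)^{-1}.
\]
For $j=(\ell,A)$, let $Y_j^T$ be $\gamma_\ell^T(I+\Phi A)^{-1}$, scaled so that its
first entry is $1$. If $C$ is adjacent to $j$, all the rows of $\bar C-\bar A$ are
multiples of $Y_j^T$, so $\bar C-\bar A=(\bar Ce_1-\bar Ae_1)Y_j^T$. Thus (a) holds,
for $k=C$, with
\[
Z_k:=\begin{pmatrix}1\\ \bar Ce_1\end{pmatrix},\qquad
C_k:=\begin{pmatrix}0\\ \bar C\end{pmatrix},\qquad
A_j:=\begin{pmatrix}-Y_j^T\\ \bar A-\bar Ae_1Y_j^T\end{pmatrix}.
\]
We take $\Phi:=\eps\Phi_0$, for a generic real matrix $\Phi_0$. This gives (b).

For (c), it suffices to show that the vectors $Z_k$ of a set $X$ of at most $s$ good
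matrices are independent when $\Phi$ is generic. This is a variant of Lov\'asz's
results on generic sections of flats~\cite{Lo}. We derive it from Rado's
theorem~\cite{Ra}: subspaces have linearly independent representatives if any $q$ of
them span a space of dimension at least $q$, for every $q$.

Put $U_C:=\{(x,Cx)\mid x\in\reals^s\}\subseteq\reals^{s+m}$. No subset of $X$ is
deficient, so any $q$ of these spaces span a space of dimension at least $s+q-1$. Pick
generic vectors $u_C\in U_C$. By Rado's theorem, applied modulo $U_C$, the vectors
$u_{C'}$ with $C'\ne C$ are independent modulo $U_C$, for each $C\in X$. So the $u_C$
are independent, and their span meets each $U_C$ only in $\langle u_C\rangle$. The
same is then true of a generic $(m+1)$-dimensional space that contains this span. It
follows that a generic $(m+1)$-dimensional space meets the $U_C$ in independent lines.

The spaces $\Pi_\Phi:=\{(x,y)\mid x+\Phi y\in\reals e_1\}$ are all the complements of
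$\langle e_2,\ldots,e_s\rangle\times\{0\}$, so this applies to $\Pi_\Phi$ for generic
$\Phi$. The line $\Pi_\Phi\cap U_C$ is spanned by $((I+\Phi C)^{-1}e_1,\bar Ce_1)$, and
the isomorphism $(x,y)\mapsto(e_1^T(x+\Phi y),y)$ from $\Pi_\Phi$ to $\reals^{m+1}$
sends this vector to $Z_k$.
\end{proof}

By (c), for each set $X$ of at most $s$ good matrices and each $k_0\in K$, there is a
vector $\vartheta\in\reals(\eps)^{m+1}$ such that, for $k\in X$, $\vartheta\cdot Z_k$ is
$1$ if $k=k_0$ and $0$ otherwise. Fix these finitely many vectors, and a positive
integer $D$ such that all of them satisfy $\eps^D\vartheta=O(\eps^2)$.

\subsection{The point set}

In this subsection the combinatorial data are fixed, and $O(\cdot)$ and $o(\cdot)$
refer to $\eps\to0^+$. The points depend on $\eps$ and on the following real \emph{parameters}.
\begin{center}
\begin{tabular}{ll}
Parameters & Order\\ \hline
the coordinates of $\eta\in\reals^s$ and $\theta\in\reals^{m+1}$ & $1$\\
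$\zeta_j$, for $j\in J$ & $5/2$\\
$\alpha_g$ and the coordinates of $t_g,\,h[g,v]\in\reals^2$, for $g\in I$, $v\in V(H)$ & $D+3$\\
two \emph{noise} parameters $\xi,\xi'$ for each point & $2D+6$
\end{tabular}
\end{center}
A parameter of order $a$ gets the value $\eps^{a'}$, for some $a'\in(a,a+1/10)$. We
choose all these exponents so that, together with $1$, they are linearly independent
over $\mathbb{Q}$. A quantity is \emph{negligible} if it is $O(\eps^{2D+13/2})$, and is
thus much smaller than every noise parameter. Put
\[
y_j:=\eta\cdot Y_j,\qquad z_k:=\theta\cdot Z_k,\qquad
\sigma_j:=y_j+\zeta_j,\qquad\sigma_k:=z_k,
\]
and $p_j:=(1,\sigma_j)$, $p_k:=(0,\sigma_k)$. The set $P$ has two kinds of points, each
point with its own $\xi$ and $\xi'$. For $g\in I$ and $v\in V(H)$, it has the \emph{near point}
\begin{equation}\label{eq:near}
\xx(g,v):=(1+\alpha_g)\bigl(p_v+h[g,v]\bigr)+t_g+(\xi,\xi').
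\end{equation}
For each of the distinct edges $[g,e]$, with $g\in I$ and $e=jk\in E(H)$, it has the \emph{far point}
\begin{equation}\label{eq:far}
\xx[g,e]:=\frac{1}{\xi'}\,(1,\;\beta+\xi),
\end{equation}
where $\beta$ is the slope of the line through $p_j+h[g,j]$ and $p_k+h[g,k]$.

\begin{lemma}\label{lem:sign}
A nonzero real polynomial in the coordinates of $P$ has a fixed nonzero sign for all
sufficiently small $\eps$. This sign stays the same if each parameter is multiplied by a factor $1+o(1)$.
\end{lemma}

\begin{proof}
The noise parameters move the points independently over open sets. So the polynomial
becomes a nonzero rational function of $\eps$ and the parameters. By the choice of the
exponents, one monomial dominates its numerator, and one dominates its denominator.
\end{proof}

In particular, $P$ has no collinear triple when $\eps$ is small. A \emph{target} is a pair
$\tau=(i,e)\in I\times E(H)$. For $e=jk$, it stands for the three points $\xx(i,j)$,
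$\xx(i,k)$, and $\xx[i,e]$. By Lemmas~\ref{lem:copies} and~\ref{lem:sample},
\begin{equation}\label{eq:count}
|P|\le|I|\,|V(H)|+|E(H)|\,|G|/p\le3\,|I|\,|E(H)|/F ,
\end{equation}
so there are at least $F|P|/3$ targets. Writing $(x,y)$ and $(x',y')$ for the two near
points of a target, its three points are collinear if and only if
\[
\Delta:=(\beta+\xi)(x-x')-(y-y')-\xi'(xy'-x'y)
\]
vanishes, where $\beta$, $\xi$, and $\xi'$ belong to the far point. Formulas~\eqref{eq:near}
and~\eqref{eq:far} give $\Delta=O(\eps^{2D+6})$, for any bounded heights $\sigma_v$.

\paragraph{Collapsing a target.}
Fix a target $\tau=(i,j_0k_0)$, and put $\mu:=\eps^2$ and $\nu:=\eps^D$. We construct a
point set $P_\tau$, in which this target is collinear, in three steps.

\smallskip\noindent\emph{Step 1.}
Add $\mu$ to the height of every $j\in J$ with $\ell(j)=\ell(j_0)$, and add $\nu$ to the
height of $k_0$. Denote the resulting heights and points by $\sigma'_v$ and $p'_v$, and
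recompute~\eqref{eq:near} and~\eqref{eq:far} with them. Let $\Delta_0$ be the resulting
value of $\Delta$ for $\tau$, and put $f:=-\Delta_0/(\mu\nu)=O(\eps^{D+4})$.

\smallskip\noindent\emph{Step 2.}
Put $a_j:=\theta^TA_j\eta$ and $c_k:=\theta^TC_k\eta$. By Lemma~\ref{lem:chart}(a), we have
$y_jz_k=c_k-a_j$ on all the edges of $\Hh$. Define the bounded vectors
\[
w_j:=\bigl(y_j-\sigma'_j,\;\;\sigma'_j(y_j-\sigma'_j)+a_j\bigr),\qquad
w_k:=\bigl(z_k,\;\;c_k-\sigma'_kz_k\bigr).
\]
Writing $w_v=(w_v^x,w_v^y)$ and expanding, we get, for each edge $jk$ of $\Hh$,
\begin{equation}\label{eq:key}
(\sigma'_j-\sigma'_k)(w_j^x-w_k^x)-(w_j^y-w_k^y)=(\sigma'_j-y_j)(\sigma'_k-z_k).
\end{equation}
The right-hand side is $0$ if $k\ne k_0$, it is $\zeta_j\nu$ if $k=k_0$ and $j\ne j_0$, and it
is $(\mu+\zeta_{j_0})\nu$ on the edge $j_0k_0$. Note that $f\zeta_j\nu$ is negligible, and so is
$f\eps^{D+3}$. We now move each near point $\xx(i,v)$ of the copy $i$ by $fw_v$. The far point of
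$\tau$ has $\beta=\sigma'_{j_0}-\sigma'_{k_0}+O(\eps^{D+3})$. So, by~\eqref{eq:key}, this changes
$\Delta$ by $f\mu\nu=-\Delta_0$, up to a negligible error.

\smallskip\noindent\emph{Step 3.}
Now $\Delta$ is negligible. It is an affine function of $y$, with coefficient $-1+o(1)$. So a
negligible vertical shift of $\xx(i,j_0)$ makes it vanish. The three points of $\tau$ are now
distinct and lie on a non-vertical line.

\paragraph{What a test can see.}
Let $Q$ be a set of at most $s$ points of $P$. Let $I_Q$ be the set of the copies that have a near
point in $Q$. Let $V_Q$ consist of the vertices $v$ of the near points of $Q$, and of the endpoints
of the edges $e$ of its far points. It has at most $s$ vertices in each class. Fix a closed forest
$S_Q\supseteq V_Q$, as in Lemma~\ref{lem:closed}. We say that $Q$ \emph{touches} the target $(i,e)$
if $i\in I_Q$ and $e$ is an edge of $S_Q$. Thus $Q$ touches at most $4s|Q|$ targets.

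\begin{proposition}\label{prop:same}
If $Q$ does not touch $\tau$, then each real polynomial in the coordinates of the points of $Q$ has
the same sign on $P$ and on $P_\tau$, for all sufficiently small $\eps$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:sign}, it suffices to obtain the positions of these points in $P_\tau$ from the
formulas that define $P$, by multiplying each parameter by $1+o(1)$.

We first reproduce Step~1. Any $s$ of the vectors $\gamma_\ell$ are independent. So there is a real
vector $\chi$ such that, for the labels $\ell$ that occur in $V_Q$, $\chi\cdot\gamma_\ell$ is $1$ if
$\ell=\ell(j_0)$ and $0$ otherwise. Add $\mu\chi$ to $\eta$. By Lemma~\ref{lem:chart}(b), the height
of each $j\in V_Q$ becomes $\sigma'_j+O(\eps^3)$, and we remove the error by changing $\zeta_j$. Add
$\nu\vartheta$ to $\theta$, where $\vartheta$ is the vector fixed for $V_Q\cap K$ and $k_0$. All the
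vertices of $V_Q$ now have the heights $\sigma'_v$, and the points of $Q$ depend on no other heights.
We have changed parameters of order $1$ by $O(\eps^2)$, and parameters of order $5/2$ by $O(\eps^3)$.
If $i\notin I_Q$, Steps~2 and~3 do not affect $Q$, and we are done.

Otherwise, $j_0k_0$ is not an edge of the forest $S_Q$, so the right-hand side of~\eqref{eq:key} is
$O(\eps^{D+5/2})$ on all of its edges. By changing the second coordinates of $w$ by $O(\eps^{D+5/2})$,
going outwards from the roots, we get a redrawing $w'$ of $S_Q$ with respect to the points $p'_v$. Its
coefficients $\lambda_{jk}=w^x_j-w^x_k$ are bounded, and $f(w'_v-w_v)$ is negligible. Apply
Proposition~\ref{prop:absorb} to $w'$, with $I_0:=I_Q$, and with $E_0$ the set of the edges of the far
points of $Q$. Add $fd[g,v]$ to $h[g,v]$, $f\lambda_g$ to $\alpha_g$, and $fd_g$ to $t_g$. These are
changes of $O(\eps^{D+4})$ in parameters of order $D+3$.

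A near point $\xx(g,v)$ of $Q$ moves by $f(d[g,v]+\lambda_gp'_v+d_g)+O(f\eps^{D+3})$. Up to a negligible
error, this is $fw_v$ if $g=i$, and $0$ otherwise. For a far point of $Q$, the vector that defines $\beta$
is $p'_j-p'_k+O(\eps^{D+3})$, and it changes by $O(f)$ times $p'_j-p'_k$. So $\beta$ changes by
$O(f\eps^{D+3})$, which is negligible too. All these errors, and the shift in Step~3, are accounted for
by negligible changes of the noise parameters.
\end{proof}

\paragraph{Completing the proof.}
Let $0<\delta<1/3$ and $3\le s\le(\log n)^{\delta/12}$, and put
$F:=\lceil2^{(\log n)^\delta/s^{12}}\rceil$. Then $s^{12}\log F\le2(\log n)^\delta$.
By~\eqref{eq:size} and~\eqref{eq:count}, $\log|P|=\tilde O((s^{12}\log F)^3)$, so $|P|\le n$ once $n$
exceeds a threshold that depends only on $\delta$. To get exactly $n$ points, take $\lfloor n/|P|\rfloor$
instances of $P$, with separate parameters, and add points whose coordinates are further parameters,
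keeping all the exponents rationally independent. From now on, $P$ denotes this larger set. It has no
collinear triple, and it has at least $Fn/6$ targets. Any $s$ of its points touch at most $4s^2$ targets,
and Proposition~\ref{prop:same} continues to hold.

Consider an $s$-local tree that tests for collinearity. It has finitely many tests, so we can fix $\eps$
small enough for Proposition~\ref{prop:same} to apply to all of them and to all the targets. If some target
$\tau$ were not touched by any test on the path of $P$, then $P_\tau$ would follow the same path and receive
the wrong answer. So this path has at least $Fn/(24s^2)$ tests. We have shown:

\begin{theorem}\label{thm:main}
Let $0<\delta<1/3$, let $n$ be sufficiently large in terms of $\delta$, and let
$3\le s\le(\log n)^{\delta/12}$. Every $s$-local decision tree, of any degree, that decides whether $n$
points in the plane contain a collinear triple has depth at least
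\[
\frac{n}{24s^2}\cdot2^{(\log n)^\delta/s^{12}} .
\]
\end{theorem}

\begin{corollary}
For constant $s$, the depth is $\Omega\bigl(n\,2^{(\log n)^\delta}\bigr)$, for any $\delta<1/3$. For
$s\le(\log n)^{1/40}$, it is $n\log^{\omega(1)}n$. The same bounds hold for computing the order type of
$n$ points in the plane, and for finding a triangle of minimum area that they span.
\end{corollary}

\noindent\textbf{Remark.}
The proof charges a test only for the set of points that it involves. The bound therefore holds even if a
test returns the signs of any finite number of polynomials in the same $s$ points, and in particular for
arbitrary semi-algebraic predicates on $s$ points.

%-------------------------------------------------------------------------
\section{Extensions} \label{sec:ext}
%-------------------------------------------------------------------------

\subsection{Tests that involve the entire input}

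In problems (i) and (ii), each input object has a degree of freedom that does not affect the answer. We
use it to turn tests of bounded degree into local ones.

Replace each point $(x_r,y_r)$ by the portion of its dual line $Y=x_rX-y_r$ between $X=-\lambda_r$ and
$X=\lambda'_r$. No three of the segments obtained from $P$ are concurrent. Three of those obtained from
$P_\tau$ are, provided that the $\lambda$'s are large. Let $\varphi$ be a nonzero polynomial of degree at
most $d$ in the endpoints. After the substitution, we can write it as $\sum_a\lambda^a\varphi_a$, where the
exponent vectors $a$ have sum at most $d$, and each $\varphi_a$ is a polynomial in the points. Let $a$ be
the lexicographically largest vector with $\varphi_a\ne0$.

We claim that $\varphi_a$ involves only the at most $d$ points $r$ for which $\lambda_r$ or $\lambda'_r$
occurs in $\lambda^a$. Let $r$ be any other index. Perform the substitution for all the other segments, and
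let $\psi(u,u')$ be the coefficient of $\lambda^a$, regarded as a function of the endpoints $u,u'$ of the
$r$th segment. By the maximality of $a$, substituting for $u$ and $u'$ too yields an expression that is free
of $\lambda_r$ and $\lambda'_r$. That is, $\psi$ does not change when $u$ and $u'$ move along a common
non-vertical line. Hence $\psi(u,u)=\psi(u,u')=\psi(u',u')$ whenever $u$ and $u'$ have different
$X$-coordinates. So $\psi$ does not depend on $u$ and $u'$, which proves the claim.

Given a tree of degree $d$, apply Lemma~\ref{lem:sign} and Proposition~\ref{prop:same}, with
$s:=\max\{d,3\}$, to the leading coefficients $\varphi_a$ of its tests, and fix a sufficiently small $\eps$.
Each $\varphi_a$ then has the same nonzero sign on $P$ and on all but at most $4s^2$ of the sets $P_\tau$.
Now choose $\lambda_1\gg\lambda'_1\gg\lambda_2\gg\cdots\gg1$, so that $\varphi$ has the sign of $\varphi_a$
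in all these finitely many cases. The argument for Theorem~\ref{thm:main} then applies.

For problem (ii) we use the vectors $\lambda_r(x_r,y_r,1)$ instead. Here it is immediate that $\varphi_a$
involves at most $d$ points, and the rest is the same. We thus obtain:

\begin{theorem}\label{thm:seg}
For every constant $d$ and every $\delta<1/3$, an algebraic decision tree of degree $d$ that decides whether
three of $n$ segments in the plane are concurrent, or whether three of $n$ vectors in $\reals^3$ are
linearly dependent, has depth $\Omega\bigl(n\,2^{(\log n)^\delta}\bigr)$.
\end{theorem}

\subsection{Randomized trees}

Consider a probability distribution on $s$-local trees of depth at most $T$, which errs on each input with
probability at most $1/3$. Fix $\eps$ so that, with probability at least $0.99$, it is small enough for the
tree that is drawn. Choose a target $\tau$ uniformly at random. The answers on $P$ and on $P_\tau$ must differ
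with probability at least $1/3$. By Proposition~\ref{prop:same}, they differ with probability at most
$0.01+24s^2T/(Fn)$. Hence:

\begin{theorem}
Theorem~\ref{thm:main} holds, up to a constant factor, for randomized trees with two-sided error.
\end{theorem}

%-------------------------------------------------------------------------
\section{Discussion}
%-------------------------------------------------------------------------

Our bounds separate collinearity testing from \textsc{3Sum} in local decision trees, but they are still of
the form $n^{1+o(1)}$, and we do not know whether $\Omega(n^{1+c})$ tests are needed for some $c>0$. For
constant $s$, the graph $H$ has size polynomial in $F$. The only superpolynomial loss is in the order of the
group $G$. A gluing that satisfies Proposition~\ref{prop:absorb} with $F^{O(1)}$ copies, and with the same
amount of sharing, would give a bound of $n^{1+c}$, with $c$ depending on $s$.

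For points given by their Cartesian coordinates, our proof does need the tests to be local. Such points have
no spare degree of freedom, so the argument for Theorem~\ref{thm:seg} does not apply to them. Neither do our
results apply to algebraic computation trees, whose tests can have both a high degree and many variables.

\end{document}
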